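\documentclass{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\IL}{\mathrm{I^L}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

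\title{A Brunn--Minkowski theorem for SLE along holomorphic motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Loewner energy is the action of the Schramm--Loewner evolution, and it is plurisubharmonic along holomorphic motions of curves. We show that this convexity survives integration over the random curve. For $\kappa\leqslant 8/3$, minus the logarithm of the probability that chordal $\mathrm{SLE}_\kappa$ avoids a closed set in a given homotopy class is subharmonic along every holomorphic motion of that set. This fails for every $\kappa\in(8/3,4]$.

We deduce a Brunn--Minkowski inequality for SLE. When the ambient domain moves as well, the same convexity holds for the partition function after a correction by the Loewner energy of the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

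The Loewner energy $\IL$ of a Jordan curve has a probabilistic role and a geometric one. It describes the concentration of $\mathrm{SLE}_\kappa$ near a given curve \cite{CW}, and it is a K\"ahler potential for the Weil--Petersson metric on the universal Teichm\"uller space \cite{TT,W19}. Wang \cite{W26} singles out the reason for this coincidence as a question that still lacks a satisfactory answer. For fixed $\kappa>0$, the K\"ahler structure has been studied through local objects such as integration by parts formulas and relative entropies; see for instance \cite{Cai,CHY}.

For deterministic curves, plurisubharmonicity also has global consequences. The Loewner energy has exactly one minimizer in each isotopy class of Jordan curves through $n\geqslant3$ points \cite{BJRW}. Martino and Wang \cite{MW} recently proved the same statement for the M\"obius energy. They join two competitors by a holomorphic disk of curves, using a theorem of Forstneri\v c \cite{F}, and apply a mean value inequality to the energy. In their argument an isotopy class behaves like a convex set, and the energy like a convex function. A related notion of convexity appears in the work of Lotay and Pacini \cite{LP}.

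In finite dimensions, convexity is preserved by integration as well as by minimization. This is the content of the Brunn--Minkowski and Pr\'ekopa theorems. Their complex versions are due to Berndtsson \cite{B98}, and require a symmetry in the integration variables; see also \cite{BB}. The purpose of this paper is to prove such a theorem for integration over SLE curves.

\subsection{Convexity via holomorphic motions}

A \emph{chord} is a simple curve in the upper half-plane $\Hh$ from $0$ to $\infty$. An \emph{obstacle} is a relatively closed set $E\subset\Hh$ which is bounded and at positive distance from $0$. A \emph{class} $\tau$ is a nonempty homotopy class of chords in $\Hh\setminus E$.

A holomorphic motion of $E$ in $\Hh$ is a family of injections $f_\lambda\colon E\to\Hh$, holomorphic in $\lambda\in\D$, with $f_0=\mathrm{id}$. By S\l odkowski's theorem \cite{Sl} it extends to a motion of the sphere by homeomorphisms which fix every point outside $\Hh$. We set $\tau_\lambda=f_\lambda(\tau)$. Throughout, $\gamma$ is a chordal $\mathrm{SLE}_\kappa$ in $(\Hh;0,\infty)$.

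\begin{theorem}\label{th:main}
Let $0<\kappa\leqslant 8/3$. For every obstacle, every class and every holomorphic motion, the function
\[
\lambda\longmapsto-\log\Pp(\gamma\in\tau_\lambda)
\]
is subharmonic. For each $\kappa\in(8/3,4]$, this fails for some finite obstacle.
\end{theorem}

For $E=\{z_1,\dots,z_n\}$, the theorem says that $-\log\Pp(\gamma\in\tau)$ is plurisubharmonic on the universal cover of the configuration space. The range of $\kappa$ includes the scaling limit of loop-erased random walk ($\kappa=2$), and ends at the conjectured scaling limit of self-avoiding walk.

Real convexity follows, with level lines of harmonic functions in place of Minkowski combinations. Let $E$ be an obstacle, and let $S_1,\dots,S_m\subset\Hh\setminus E$ be disjoint bounded domains at positive distance from $0$. Suppose that each $S_i$ is conformally identified with the strip $\{0<\Re w<1\}$, or with its quotient by a vertical translation. For $t\in(0,1)^m$, let $E_t$ be the closure in $\Hh$ of the union of $E$ and the lines $\{\Re w=t_i\}\subset S_i$. Let $\tau_t$ be a class for $E_t$ which varies continuously with $t$.

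\begin{corollary}\label{cor:BM}
For $0<\kappa\leqslant8/3$, all $t,t'\in(0,1)^m$ and all $a\in[0,1]$, we have
\[
\Pp\big(\gamma\in\tau_{(1-a)t+at'}\big)\geqslant\Pp(\gamma\in\tau_t)^{1-a}\,\Pp(\gamma\in\tau_{t'})^{a}.
\]
In particular, if $\tau$ is a class for $\{z_1,\dots,z_n\}$, then
\[
(t_1,\dots,t_n)\longmapsto\Pp\big(\gamma\in\tau,\ \dist(\gamma,z_j)>e^{t_j}\text{ for all }j\big)
\]
is log-concave on the set where the disks $\overline B(z_j,e^{t_j})$ are disjoint and contained in $\Hh$.
\end{corollary}

\subsection{Convexity via the Loewner energy}

To prove Theorem \ref{th:main} we must let the boundary move too, and this is where $\IL$ enters. Write
\[
h=\frac{6-\kappa}{2\kappa},\qquad c=h\,(3\kappa-8)
\]
for the boundary exponent and the central charge. Let $\Hh^*$ be the lower half-plane. Consider conformal maps $f_\lambda$ defined near the closure of $\Hh^*$ in the sphere and holomorphic in $\lambda$. Let $\Omega_\lambda$ be the complement of $f_\lambda(\overline{\Hh^*})$, and let $z_j(\lambda)\in\Omega_\lambda$ be finitely many distinct holomorphically moving points. Let $\tau_\lambda$ be a continuously varying class of chords from $f_\lambda(0)$ to $f_\lambda(\infty)$ avoiding these points.

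Choose the conformal map $g_\lambda\colon\Omega_\lambda\to\Hh$ so that $\psi_\lambda=g_\lambda\circ f_\lambda$ fixes $0$ and satisfies $\psi_\lambda(w)\sim w$ at $\infty$. The partition function of the class is
\[
\mathcal Z(\lambda)=\psi_\lambda'(0)^h\,\Pp\big(\gamma\in g_\lambda(\tau_\lambda)\big).
\]

\begin{theorem}\label{th:boundary}
For $0<\kappa\leqslant8/3$, the function
\[
\lambda\longmapsto-\log\mathcal Z(\lambda)-\frac{c}{24}\,\IL(\partial\Omega_\lambda)
\]
is subharmonic.
\end{theorem}

The proof is a maximum principle for the Levi form of this function, which is a Hermitian form on an infinite-dimensional space of deformations. Two difficulties arise. The first is that the evolution equation of the Levi form contains a quadratic term with the wrong sign. We show that this term is a residue at the tip of the curve, and that it vanishes on null vectors. The second is that the space of configurations is not compact, and we know nothing about the derivatives of $\mathcal Z$ near its ends. We therefore solve a penalized equation whose solution is controlled outside a compact set. The barrier which makes this possible comes from an extremal problem for disjoint domains, and we prove its convexity with the filling argument of \cite{MW}.

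Several other ingredients have precedents. The commutation relation \eqref{eq:ward} is the usual compatibility of Ward identities with the level two equation, see \cite{FW,Du}. Null vector arguments go back to \cite{Ha,CF}, and exponential penalization is used to approximate plurisubharmonic envelopes in \cite{Be}. Proposition \ref{pr:u}(3) is a variant of the plurisubharmonicity of extremal length \cite{Mi}.

\textbf{Structure of the paper:} Section \ref{sec:prelim} introduces the Levi form. In Section \ref{sec:null} we study its null vectors, and in Section \ref{sec:extremal} we construct the barrier. Section \ref{sec:psh} proves all the statements for $\kappa\leqslant8/3$. Section \ref{sec:fail} treats $\kappa>8/3$.

\textbf{Notation:} For a meromorphic function $v$, we set $\bar v(w)=\overline{v(\bar w)}$. We write $[a,b]=ab'-a'b$. For holomorphic functions on $\Hh^*$, we write $\langle f,g\rangle=\pi^{-1}\int_{\Hh^*}f'\overline{g'}$ and $\|f\|^2=\langle f,f\rangle$. A Hermitian form and its polarization are denoted by the same letter. The symbol $\fint$ denotes the mean over a circle centered at $\lambda=0$.

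\section{Preliminaries}\label{sec:prelim}

\subsection{SLE and marked configurations}

For $\kappa\leqslant4$, the curve $\gamma$ is a chord and almost surely misses any given point \cite{RS}. Let $M$ be the set of \emph{states} $X=(z,\tau,s)$, where $z=(z_1,\dots,z_n)$ consists of distinct points of $\Hh$, $\tau$ is a class for these points, and $s\in\R$. It is a covering of an open subset of $\C^n\times\R$. The function $\Pi(X)=\Pp(\gamma\in\tau)$ is positive and continuous.

To a meromorphic function $a(w)$ we associate the complex vector field
\[
\Vc_a=\sum_j\Big(a(z_j)\partial_{z_j}+a(\bar z_j)\partial_{\bar z_j}+\tfrac12\big(a'(z_j)+a'(\bar z_j)\big)\partial_s\Big).
\]
Then $[\Vc_a,\Vc_b]=\Vc_{[a,b]}$. We set
\[
\partial_x=-\Vc_1,\qquad\Sc=\Vc_w,\qquad\Dc=\Vc_{2/w},\qquad\Lc=\tfrac\kappa2\partial_x^2+\Dc,\qquad\Lc_F=\Lc-\kappa(\partial_xF)\partial_x.
\]
Let $g_t$ be the Loewner maps and $W_t$ the driving function. Let $X_t$ be the continuous path in $M$, started at $X$, with coordinates $g_t(z_j)-W_t$ and $s+\sum_j\log|g_t'(z_j)|$. Its generator is $\Lc$, and $\Pi(X_t)$ is a martingale converging to $\mathbf 1_{\{\gamma\in\tau\}}$. The functions
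\[
\ell=-\sum_j\log\Im z_j,\qquad r=\ell+s
\]
are annihilated by $\partial_x$, and satisfy $\Dc\ell=\sum_j2|z_j|^{-2}>0$ and $\Dc r\geqslant0$. By Koebe's theorem, $r(X_t)$ increases to an almost surely finite limit $r_\infty$.

A \emph{corridor} is a simply connected domain $D\subset\Hh$ such that $\Hh\setminus D$ is an obstacle. Let $\Phi_D\colon D\to\Hh$ be conformal, with $\Phi_D(0)=0$ and $\Phi_D(w)\sim w$ at $\infty$. For $\kappa\leqslant8/3$, the restriction formula \cite[Theorem 6.5]{LSW} reads
\begin{equation}\label{eq:restr}
\Phi_D'(0)^h=\E\Big[\mathbf 1_{\{\gamma\subset D\}}\exp\Big(c\int_0^\infty\mu_t\,\dd t\Big)\Big].
\end{equation}
Here $-6\mu_t$ is the Schwarzian derivative at $0$ of $\Phi_{D(t)}$, where $D(t)=g_t(D\setminus\gamma[0,t])-W_t$. The integral is finite on $\{\gamma\subset D\}$. Equivalently, $\mu_t$ is the half-plane capacity of the image of $\Hh\setminus D(t)$ under $w\mapsto-1/w$. Hence
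\begin{equation}\label{eq:mu}
\mu_t\geqslant\tfrac12\big(\Im(1/w)\big)^2\qquad\text{for all }w\in\Hh\setminus D(t).
\end{equation}

\subsection{Holomorphic families of domains}

We use two results from complex analysis.

\textbf{(F)} \cite{F} Let $(C_\zeta)_{|\zeta|=1}$ be a smooth family of smooth Jordan curves in $\C$, each surrounding $0$. It extends to a continuous family of smooth Jordan curves $(C_\lambda)_{|\lambda|\leqslant1}$ whose total space is foliated by graphs of zero-free functions, holomorphic in $\D$ and continuous in $\overline\D$. The interiors of these curves form a pseudoconvex domain over $\D$.

\textbf{(V)} \cite{MY,HMY} Consider a pseudoconvex family of smoothly bounded simply connected domains $D^\lambda$, with holomorphic sections $a(\lambda)\neq b(\lambda)$. Then $-\log\crad(a(\lambda),D^\lambda)$ and $\log\cosh d_\lambda(a(\lambda),b(\lambda))$ are subharmonic. Here $\crad$ is the conformal radius and $d_\lambda$ is the hyperbolic distance of curvature $-4$.

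\subsection{The Levi form}

Let
\[
v_p(w)=\frac1{p-w}-\frac1p.
\]
A \emph{test field} at $X$ is a finite linear combination $v$ of the $v_p$, with $p\in\Hh\setminus\{z_1,\dots,z_n\}$. For small $\lambda$, put $f_\lambda=\mathrm{id}+\lambda v$, and define $\Omega_\lambda$, $g_\lambda$ and $\psi_\lambda$ as in the introduction. Let $X_\lambda$ be the state near $X$ with coordinates $\psi_\lambda(z_j)$ and $s+\sum_j\log|\psi_\lambda'(z_j)|$. For a smooth function $F$ on $M$, define
\[
B_F(v)=\partial_\lambda\partial_{\bar\lambda}F(X_\lambda)\big|_{\lambda=0}.
\]
We write $v^a(w)=(v(w)-v(a))/(w-a)$ and $D_p=\Vc_{v_p}$. We adopt the following convention: \emph{if a function already depends on an auxiliary point $q$, then $\Vc_a$ acts on it with the additional term $a(q)\partial_q+2a'(q)$.}

\begin{lemma}\label{lm:B}
For $p\in\Hh$ and $q\in\Hh^*$, we have $B_F(v_p,v_{\bar q})=D_pD_qF$. Moreover,
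\begin{gather}
\partial_\lambda\partial_{\bar\lambda}\log\psi_\lambda'(0)\big|_{0}=-2\|v^0\|^2,\qquad
B_{\log z_j}=-\langle v^0,v^{\bar z_j}\rangle-\langle v^{z_j},v^0\rangle,\label{eq:B1}\\
B_s=-2\Re\sum_j\langle v^{z_j},v^{\bar z_j}\rangle,\qquad
B_\ell=\sum_j\big(\|v^{z_j}\|^2+\|v^{\bar z_j}\|^2\big).\label{eq:B2}
\end{gather}
\end{lemma}

\begin{proof}
The Taylor coefficients of $g_\lambda$ in $(\lambda,\bar\lambda)$ are holomorphic in $\Hh$, and $\psi_\lambda$ is real on $\R$. Up to terms in $\lambda^2$, in $\bar\lambda^2$ and of higher order, this gives
\[
\psi_\lambda=\mathrm{id}+\lambda v+\bar\lambda\bar v+|\lambda|^2\big(v\bar v'-[v,\bar v]_-\big).
\]
The subscript denotes the sum of the polar parts in $\Hh^*$, normalized to vanish at $0$. Thus $B_F(v)=\Vc_v\Vc_{\bar v}F-\Vc_{[v,\bar v]_-}F$. The first assertion follows, since $-[v_p,v_q]_-=(v_p(q)\partial_q+2v_p'(q))v_q$.

For $a,b\in\{0,z_j,\bar z_j\}$, direct computation gives
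\begin{gather*}
D_p\frac1{(q-a)(q-b)}=\frac1{(p-q)^2}\Big(\frac1{(p-a)(q-b)}+\frac1{(p-b)(q-a)}\Big),\\
\langle v_p^a,v_{\bar q}^{\bar b}\rangle=-\frac1{(p-q)^2(p-a)(q-b)}.
\end{gather*}
Apply these formulas to $v_q'(0)$, $D_q\log z_j$, $D_qs$ and $D_q\ell$.
\end{proof}

Let $\Hc$ be the Hilbert space of triples $V=(v,\xi,\sigma)$, where $v$ is holomorphic in $\Hh^*$ with $v(0)=0$, $\xi\in\C^n$, $\sigma\in\C$, and
\[
|V|^2=\|v'\|^2+|v(-\ii)|^2+|\xi|^2+|\sigma|^2<\infty.
\]
A test field defines an element of $\Hc$ through $\xi_j=v(z_j)$ and $\sigma=\sum_jv'(z_j)$. We denote by $e_p$ the element defined by $v_p$. For a general $V$, the value $v(z_j)$ in the definition of $v^{z_j}$ means $\xi_j$.

Every vector $(0,\xi,\sigma)$ is obtained by integrating $e_p$ against affine functions of $p$ along small circles around the $z_j$. Also, $p^2e_p$ converges weakly to $e_\infty=(w,z,n)$ as $p\to\infty$ along a ray in $\Hh$. It follows that test fields are dense in $\Hc$.

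Since $v^a(w)=\int_0^1v'(a+t(w-a))\,\dd t$, we have
\begin{equation}\label{eq:hardy}
\|v^a\|\leqslant\|v'\|\qquad\text{for }a\in\Hh^*\cup\{0\}.
\end{equation}
Together with $v^{z_j}=(wv^0-\xi_j)/(w-z_j)$, this shows that the forms in \eqref{eq:B1} and \eqref{eq:B2} are bounded on $\Hc$. By the chain rule, in any coordinates on $M$,
\begin{equation}\label{eq:chain}
B_F(V)=\Hess F\big(\Xi(V),\overline{\Xi(V)}\big)+\dd F\big(\Gamma(V)\big).
\end{equation}
Here $\Gamma$ is a bounded vector-valued Hermitian form, and
\[
\Xi(V)=\sum_j\big(\xi_j\partial_{z_j}+v(\bar z_j)\partial_{\bar z_j}\big)+\tfrac12\Big(\sigma+\sum_jv'(\bar z_j)\Big)\partial_s
\]
maps $\Hc$ onto the complexified tangent space. Both depend smoothly on $X$. The \emph{Levi form} of $F$ is
\[
Q_F(V)=B_F(V)+2h\|v^0\|^2-\frac c{12}\|v'\|^2.
\]
We call a form \emph{coercive} if it dominates a positive multiple of $|V|^2$.

\begin{lemma}\label{lm:Q}
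The following statements hold.
\begin{enumerate}
\item We have $B_{\ell+2s}(V)\geqslant-3n\|v'\|^2$.
\item Let $\Psi=s^2+\sum_j|\log z_j|^2$. On any compact subset of $M$, the form $\|v'\|^2+\beta B_\Psi$ is coercive for all small $\beta>0$.
\item If $c<0$ and $\Sc F(X)\leqslant h$, then $Q_F$ at $X$ is the sum of a coercive form and a compact form.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:B2}, $B_{\ell+2s}=\sum_j(\|v^{z_j}-2v^{\bar z_j}\|^2-3\|v^{\bar z_j}\|^2)$. Now (1) follows from \eqref{eq:hardy}.

For (2), it suffices to show that $B_\Psi$ is positive definite on the finite-dimensional space $\{v=bw,\ b\in\C\}$, where $\|v'\|$ vanishes. On this space $B_s=B_{\log z_j}=0$ and $\Xi$ is injective. Since $\Psi$ is strictly convex in the coordinates $(\log z_j,s)$, we conclude by \eqref{eq:chain}.

For (3), let $N(V)=\pi^{-1}\int_{\Hh^*\setminus\D}|(v^0)'|^2$, and let $a\in\{z_j,\bar z_j\}$. By Rellich's theorem, $V\mapsto(v^a)'$ is compact into $L^2(\Hh^*\cap\D)$. The function $v^a-v^0=(av^0-v(a))/(w-a)$ gains a factor $1/w$ at infinity, so $V\mapsto(v^a-v^0)'$ is compact into $L^2(\Hh^*\setminus\D)$. Hence $B_{\log z_j}+2N$ and $B_s+2nN$ are compact. As $\Sc\log z_j=1$ and $\Sc s=n$, the form $B_F+2(\Sc F)N$ is compact. Finally, $2h\|v^0\|^2-2(\Sc F)N\geqslant0$.
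\end{proof}

\section{Null vectors of the Levi form}\label{sec:null}

From now until the end of Section \ref{sec:pen}, we assume $\kappa<8/3$. This section proves the local step of the maximum principle.

\begin{proposition}\label{pr:null}
Let $F$ and $R$ be smooth real functions near $X\in M$, with
\[
\Lc e^{-F}=e^{-R}e^{-F},\qquad\Sc F(X)\leqslant h.
\]
Assume that $Q_F\geqslant0$ near $X$ along the trajectory of $\partial_x$ through $X$, and along the forward trajectory of $\Dc$ from $X$. If $Q_F$ is not coercive at $X$, then there is $V\neq0$ such that, at $X$,
\[
Q_F(V)=0,\qquad B_R(V)+4\|v^0\|^2\geqslant0.
\]
\end{proposition}

We introduce the rational functions
\[
T(q)=\frac h{q^2}-D_qF,\qquad T_R(q)=\frac2{q^2}-D_qR.
\]
Lemma \ref{lm:B} and the identity $\langle v_p',v_{\bar q}'\rangle=6(p-q)^{-4}$ give
\begin{equation}\label{eq:K}
K(p,q):=Q_F(e_p,e_{\bar q})=-D_pT(q)-\frac{c/2}{(p-q)^4}=-D_qT(p)-\frac{c/2}{(p-q)^4}.
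\end{equation}
The last equality holds because $Q_F$ is Hermitian. In the same way, $K_R(p,q)=-D_pT_R(q)$ is the kernel of the form $B_R+4\|v^0\|^2$.

\begin{claim}\label{cl:evol}
With $\Lc_F$ and $\partial_x$ acting on $p$ and $q$ according to our convention, we have
\begin{equation}\label{eq:evol}
\Lc_FK=\kappa\,\partial_xT(p)\,\partial_xT(q)+e^{-R}\big(K_R(p,q)-T_R(p)T_R(q)\big).
\end{equation}
\end{claim}

\begin{proof}
Restore the position $x$ of the tip, and view all functions as functions of $z_j-x$, $p-x$, $q-x$ and $s$. Put $y=p-x$, $a(w)=2/(w-x)$ and $b(w)=1/(p-w)$. Then $\Lc=\frac\kappa2\partial_x^2+\Vc_a$ and $D_p=y^{-1}\partial_x+\Vc_b$. For $\mathcal T_p=D_p+hy^{-2}$ we compute
\[
\Lc\mathcal T_p-\mathcal T_p\Lc=\frac{(3\kappa-8)h}{y^4}+\frac{2\kappa h+\kappa-6}{y^3}\partial_x+\frac\kappa{y^2}\partial_x^2+\Vc_d,
\]
where
\[
d=[a,b]-\frac{\partial_xa}y+\frac{2\partial_pb}y-\frac{4b}{y^2}=\frac{2a}{y^2}.
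\]
At $x=0$ this says
\begin{equation}\label{eq:ward}
\Lc\mathcal T_p=(\mathcal T_p+2p^{-2})\Lc+cp^{-4}.
\end{equation}
Apply \eqref{eq:ward} first to $e^{-F}$ and then to $e^{-F}T(q)$. We obtain
\begin{align*}
\Lc_FT(q)&=e^{-R}T_R(q)+cq^{-4},\\
\Lc_FD_pT(q)&=(D_p+2p^{-2})\Lc_FT(q)-\kappa\,\partial_xT(p)\,\partial_xT(q).
\end{align*}
Substitute the first line into the second and use \eqref{eq:K}. The terms containing $c$ cancel, because
\[
(D_p+2p^{-2})q^{-4}=\frac2{p^2q^2(p-q)^2}=-\tfrac12\Lc(p-q)^{-4}.
\]
The remaining terms are those of \eqref{eq:evol}.
\end{proof}

By Lemma \ref{lm:Q}(3), there is $V\neq0$ with $Q_F(V,\cdot)=0$ at $X$. To evaluate \eqref{eq:evol} on $V$, we need some regularity at the tip.

\begin{claim}\label{cl:reg}
We can write $V=\beta e_\infty+\int e_p\,\dd\nu(p)$, where $\beta\in\C$ and $\nu$ is a complex measure with
\begin{equation}\label{eq:nu}
\int(|p|^{-2}+|p|^{-4})\,\dd|\nu|(p)<\infty.
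\end{equation}
The measure is carried by two rays from $0$ and a compact set, all contained in $\Hh\setminus\{z_1,\dots,z_n\}$.
\end{claim}

\begin{proof}
By \eqref{eq:K} and density, the equation $Q_F(V,e_{\bar q})=0$ is the differential equation in $q$
\[
\frac c{12}v'''+2Tv'+T'v=-\Xi(V)T,
\]
where $\Xi(V)$ differentiates in the state only. The right-hand side is rational, has at most a simple pole at $0$, and is $O(q^{-2})$ at infinity. The equation has no singularity on $\R\setminus\{0\}$. Thus $v$ extends to a sector $\{-\pi-\theta\leqslant\arg q\leqslant\theta\}$, with $\theta>0$, which contains no $z_j$.

The origin is a regular singular point, with exponents $1$ and $1\pm\omega_0$, where
\[
\omega_0^2=1+\frac{24h}{|c|}=1+\frac{24}{8-3\kappa}>4.
\]
The exponent $1-\omega_0$ is excluded by $\|v^0\|<\infty$. Since $1+\omega_0>3$, the method of Frobenius gives, for some $\alpha>0$,
\[
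v(q)=a_1q+a_2q^2+a_3q^3+O(|q|^{3+\alpha}).
\]
At infinity, $q^2T(q)$ tends to $h-\Sc F\geqslant0$. The exponents there are $1$ and $1\pm\omega_\infty$, with $\omega_\infty\geqslant1$. The condition $\|v^0\|<\infty$ excludes the terms $q^{1+\omega_\infty}$ and $q\log q$. Decreasing $\alpha$ if necessary, we get $v(q)=\beta q+O(|q|^{1-\alpha})$.

Subtract from $v$ the function $\beta q$ and a test field, so that the remainder $\tilde v$ is $O(|q|^{3+\alpha})$ at $0$. Cauchy's formula on the boundary of the sector gives $\tilde v=(2\pi\ii)^{-1}\int\tilde v(p)v_p\,\dd p$, and the measure $\tilde v(p)\,\dd p$ satisfies \eqref{eq:nu}. What remains of $V$ has the form $(0,\xi,\sigma)$, and is an integral along small circles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:null}]
On the support of $\nu$, the quantities $e_p$, $\partial_xe_p$, $\Lc_Fe_p$, $\partial_xT(p)$ and $T_R(p)$ are $O(|p|^{-2}+|p|^{-4})$. After multiplication by $p^2$, each converges weakly as $p\to\infty$ along a ray. We may therefore apply to them the functional
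\[
I(A)=\beta\lim_{p\to\infty}p^2A(p)+\int A\,\dd\nu.
\]
We have $I(e_p)=V$. Set $V_1=I(\partial_xe_p)$ and $V_2=I(\Lc_Fe_p)$.

The last expression in \eqref{eq:K} shows that
\[
K(p,q)=-q^{-1}\partial_xT(p)+O(|p|^{-2}+|p|^{-4}),
\]
uniformly as $q\to0$ along $-\ii\R_+$. Since $I(K(\cdot,q))=Q_F(V,e_{\bar q})=0$, it follows that $I(\partial_xT)=0$.

Apply $I$ to \eqref{eq:evol} in the variable $p$, and its conjugate in the variable $q$. By the product rule,
\begin{multline*}
(\Lc_FQ_F)(V)+2\kappa\Re(\partial_xQ_F)(V,V_1)+\kappa Q_F(V_1)+2\Re Q_F(V,V_2)\\
=e^{-R}\big(B_R(V)+4\|v^0\|^2-|I(T_R)|^2\big).
\end{multline*}
Here derivatives of $Q_F$ are taken with the vectors fixed. The term containing $V_2$ vanishes.

Let $\varphi(t)$ be the value of $Q_F(V+tV_1)$ at the state reached from $X$ by flowing along $\partial_x$ for time $t$. Then $\varphi\geqslant0=\varphi(0)$ near $0$. Hence $(\partial_xQ_F)(V)=0$, and the left-hand side above equals $\frac\kappa2\varphi''(0)+(\Dc Q_F)(V)$. Both terms are nonnegative by assumption.
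\end{proof}

\section{An extremal problem for disjoint domains}\label{sec:extremal}

A \emph{system} at $X$ is a family of disjoint simply connected domains $D_0,\dots,D_n\subset\Hh$, where $D_0$ is a corridor whose chords lie in $\tau$, and $z_j\in D_j$ for $j\geqslant1$. We define
\[
u(X)=e^{-s}\sup\ \Phi_{D_0}'(0)^h\prod_{j=1}^n\frac{\crad(z_j,D_j)}2,\qquad G=-\log u,
\]
with the supremum taken over all systems. By exhaustion, it suffices to consider \emph{smooth} systems. These consist of smooth Jordan domains in the sphere with disjoint closures, with $\overline{D_j}\subset\Hh$ for $j\geqslant1$.

\begin{proposition}\label{pr:u}
The function $u$ has the following properties.
\begin{enumerate}
\item It is locally Lipschitz, $\Sc u=0$, and $0<u\leqslant\Pi e^{-r}$.
\item There is a positive continuous function $b$ with $\Lc u\geqslant bu$ in the sense of distributions. Almost surely on $\{\gamma\in\tau\}$, we have $\inf_tu(X_t)>0$.
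\item For every $V\in\Hc$, we have $B_G(V)+2h\|v^0\|^2\geqslant0$ in the sense of distributions.
\end{enumerate}
\end{proposition}

\begin{proof}
\underline{Proof of (1).} Scale invariance is clear. The upper bound follows from \eqref{eq:restr} and $\crad(z_j,D_j)\leqslant2\Im z_j$.

Two configurations at small distance $\eta$ are related by a diffeomorphism of $\Hh$ which is the identity outside a compact set and a translation near each $z_j$. Its Beltrami coefficient is $O(\eta)$, and is supported in a fixed compact set $S$ missing the $z_j$. Uniformize $D_j$ onto $(\D,0)$ for $j\geqslant1$, and $D_0$ by $\Phi_{D_0}$. By the length--area method, the diffeomorphism changes the logarithm of the $j$-th factor by at most $C\eta$ times the area of the image of $S\cap D_j$ in the metric $|\dd w|/|w|$.

These areas are bounded for nearly extremal systems. For $j\geqslant1$, Schwarz's lemma keeps the image away from $0$. For $j=0$, the derivative $\Phi_{D_0}'(0)$ is bounded below, so Julia's lemma confines the image to $\{\Im w\leqslant C,\ \Im(-1/w)\leqslant C\}$. This region has finite area. Hence $G$ is locally Lipschitz.

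\underline{Proof of (2).} Until $\gamma$ leaves $D_0$, the Loewner flow carries a system at $X$ to a system at $X_t$ and preserves $e^{-s}\prod_j\crad(z_j,D_j)$. Let $b=\frac{|c|}2(\Im(1/z_1))^2$. By \eqref{eq:restr}, \eqref{eq:mu} and the Markov property,
\[
u(X)\leqslant\E\Big[u(X_t)\exp\Big(-\int_0^tb(X_{t'})\,\dd t'\Big)\Big]
\]
for every bounded stopping time $t$. This gives $\Lc u\geqslant bu$. The martingale associated with \eqref{eq:restr} has a positive limit on $\{\gamma\subset D_0\}$, so $\inf_t\Phi_{D_0(t)}'(0)>0$ there. Countably many such events cover $\{\gamma\in\tau\}$.

\underline{Proof of (3).} Let $v$ be a test field. Cutting it off near its poles, we extend $f_\lambda$ to a holomorphic motion of the sphere by diffeomorphisms, for $\lambda$ in a small closed disk. The continuous function $A(\lambda)=\log u(X_\lambda)+h\log\psi_\lambda'(0)$ is the supremum, over smooth systems in $\Omega_\lambda$, of
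\begin{equation}\label{eq:J}
h\log|(\Phi_{D_0}\circ f_\lambda)'(0)|+\sum_{j=1}^n\log\frac{\crad(f_\lambda(z_j),D_j)}{2|f_\lambda'(z_j)|}-s.
\end{equation}
We show that $A(0)\geqslant\fint A$.

Fix $\eta>0$. Divide the boundary circle into finitely many arcs, on each of which the image under $f_\zeta$ of one fixed smooth system is extremal up to $\eta$. Any two smooth systems are joined by a path of smooth systems: shrink them to small disks and a thin neighborhood of a chord, and use that homotopic chords are isotopic \cite{Ep}. We traverse such paths on very short arcs. This produces a smooth loop of systems $(D_j^\zeta)$ along which the mean of \eqref{eq:J} is at least $\fint A-2\eta$.

Choose $z_0\in\Hh$ so close to $0$ that $f_\zeta(z_0)\in D_0^\zeta$ for all $\zeta$. In the coordinate $1/(w-f_\lambda(-\ii))$, all our domains are bounded. Apply (F) to $\partial D_j^\zeta$, with the moving center $f_\lambda(z_j)$ as origin. We obtain domains $D_j^\lambda$ for all $\lambda$ in the disk.

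We check that they form a system. Let $\beta$ be a leaf of $\partial D_j^\lambda$, and let $k$ be a holomorphic function. Suppose either that $k(\zeta)\in D_j^\zeta$ for all $\zeta$, or that $k(\zeta)\notin\overline{D_j^\zeta}$ for all $\zeta$ and $k$ never meets the center. In both cases $\beta-k$ has winding number zero, so it has no zeros. Thus $k(\lambda)$ stays inside $D_j^\lambda$, respectively outside its closure.

Taking $k=f_\lambda(w)$, we see that $D_j^\lambda\subset\Omega_\lambda$, that $\overline{D_j^\lambda}$ misses the other centers, and that $D_0^\lambda$ agrees with $\Omega_\lambda$ near the two endpoints. Taking for $k$ the leaves of another domain, we see that the domains are disjoint. The class is correct by continuity in $\lambda$.

By (V), the quantity \eqref{eq:J} is superharmonic along this family. For its first term, we use
\[
-\log|(\Phi_{D_0^\lambda}\circ f_\lambda)'(0)|=\lim_{y\to0}\Big(2\log\cosh d_\lambda\big(f_\lambda(\ii y),f_\lambda(\ii/y)\big)+2\log(2y)\Big).
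\]
Hence $A(0)\geqslant\fint A-2\eta$, and we let $\eta\to0$.

Now integrate this inequality against a nonnegative test function of $X$, and let the radius tend to zero. By \eqref{eq:B1}, we obtain (3) for test fields. A nonnegative Hermitian matrix of distributions is a matrix of measures. So (3) also holds for finite combinations of test fields with coefficients depending smoothly on $X$. Locally in $X$, such combinations approximate any constant $V$ together with all derivatives, by the density argument of Section \ref{sec:prelim}.
\end{proof}

We fix $\delta=|c|/(48h)\in(0,1/6)$. By \eqref{eq:hardy} and Proposition \ref{pr:u}(3),
\begin{equation}\label{eq:slack}
Q_{(1+\delta)G}(V)\geqslant\frac{|c|}{24}\|v'\|^2.
\end{equation}
The freedom to multiply $G$ by $1+\delta$ will let us localize the problem in the next section.

\begin{lemma}\label{lm:smooth}
Given a compact subset of $M$ and $\eta>0$, there is a smooth function $\widehat G$ near that set such that $|\widehat G-G|\leqslant\eta$, $|\Sc\widehat G|\leqslant\eta$, $\Lc e^{-\widehat G}>0$, and $Q_{(1+\delta)\widehat G}$ is coercive.
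\end{lemma}

\begin{proof}
Let $G_\alpha$ be the mollification of $G$ at scale $\alpha$ in the coordinates $(z,s)$. Since $G$ is Lipschitz, mollification commutes with smooth first order operators up to $O(\alpha)$. In particular, $\Sc G_\alpha=O(\alpha)$.

Given $X$ and $V$, use a smooth finite-rank right inverse of $\Xi$ to choose $V(X')$ with $\Xi_{X'}(V(X'))=\Xi_X(V)$ and $|V(X')-V|\leqslant C|X'-X||V|$. Average \eqref{eq:slack}, evaluated on $V(X')$, against the mollifier. By \eqref{eq:chain},
\[
Q_{(1+\delta)G_\alpha}(V)\geqslant\frac{|c|}{24}\|v'\|^2-C\alpha|V|^2.
\]

Proposition \ref{pr:u}(2) says that $\Lc G\leqslant\frac\kappa2(\partial_xG)^2-b$. Thus $\partial_x^2G$ is locally bounded above. It is locally bounded below by \eqref{eq:slack}, since $\Xi$ is onto. Consequently $\partial_xG$ is a locally uniform limit of difference quotients, and is continuous. It follows that $\Lc G_\alpha\leqslant\frac\kappa2(\partial_xG_\alpha)^2-b/2$ for small $\alpha$.

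By Lemma \ref{lm:Q}(2), we can take $\widehat G=G_\alpha+\beta\Psi$, choosing first $\beta$ and then $\alpha$ small.
\end{proof}

\section{Plurisubharmonicity for $\kappa\leqslant8/3$}\label{sec:psh}

\subsection{A penalized equation}\label{sec:pen}

In this subsection we restrict $M$ to states whose chords have marked points on both sides.

\begin{proposition}\label{pr:approx}
Let $K_0\subset\{\ell\geqslant1,\ r\geqslant1\}$ be compact, and let $X_*\in K_0$. There are smooth functions $F_i$ near $K_0$, uniformly bounded above on $K_0$, such that
\[
Q_{F_i}\geqslant0\ \text{ and }\ \limsup_iF_i\leqslant-\log\Pi\quad\text{on }K_0,\qquad F_i(X_*)\to-\log\Pi(X_*).
\]
\end{proposition}

\begin{proof}
We choose, in this order, a large $m$, a small $\eps$, a small $\eta$ and a large integer $k$.

\underline{Step 1: a compact region.} On the quotient of $M$ by the flow of $\partial_x$, the Riemannian metric
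\[
\dd s^2+\sum_j|\dd\log\Im z_j|^2+\sum_{i<j}|\dd\log(z_i-z_j)|^2
\]
is complete. The length of $\Dc$ in this metric is at most $C_0\Dc\ell$, with $C_0=C_0(n)$. For $a\in\{0,1\}$, the closed set
\[
\Rc_a=\{\ell\geqslant1-a,\ r\geqslant1-a,\ \dist(\cdot,K_0)\leqslant C_0\ell+a\}
\]
is therefore invariant under $\pm\partial_x$ and under the forward flow of $\Dc$. We have $K_0\subset\Rc_0\subset\operatorname{int}\Rc_1$. Define
\[
\omega=m\,u^\delta e^{-\eps\ell}.
\]
For $\alpha>0$, the set $\Rc_1\cap\{\omega\geqslant\alpha\}$ is compact. Indeed, $u\leqslant\Pi\leqslant1$ on $\Rc_1$, so on this set $\ell$ is bounded and $\Pi$ is bounded below. The first fact gives compactness modulo translations. Large translations send $\Pi$ to zero, by Schramm's left passage formula \cite{Sc}, because there are marked points on both sides.

We set $\mathcal K=\Rc_0\cap\{\omega\geqslant1/8\}$. For large $m$, we have $\omega>1$ on $K_0$.

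\underline{Step 2: the barriers.} Take $\widehat G$ from Lemma \ref{lm:smooth} near $\Rc_1\cap\{\omega\geqslant1/20\}$. The statements in this step refer to this set. Let
\[
G_1=(1+\delta)\widehat G-\log m,\qquad G_2=\eps(2r-\ell)+\beta\Psi,
\]
where $\beta>0$ is so small that $\beta|\Psi|$ and $\beta|\Sc\Psi|$ are at most $\eta$. Note that $2r-\ell=\ell+2s$. By Lemma \ref{lm:Q}, the form $Q_{G_2}$ is coercive if $3n\eps<|c|/12$ and $\beta$ is small.

Let $H$ be a regularized maximum of $G_1$ and $G_2$ at scale $\eta$. The regularized maximum is smooth, convex, nondecreasing, and commutes with the addition of constants. Hence $Q_H$ is coercive. Also $\Sc H\leqslant h/2$ for small $\eps$ and $\eta$, and
\begin{equation}\label{eq:H}
e^{-H}=e^{O(\eta)}\min\big(mu^{1+\delta},\ e^{\eps\ell-2\eps r}\big).
\end{equation}
The first entry of the minimum is $\omega e^{\eps\ell}u$. The second is at least $e^{\eps\ell}u$ if $\eps\leqslant1/2$. Thus $H=G_1$ on $\{\omega\leqslant1/5\}$.

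Let $\chi\leqslant1/2$ be smooth, concave and nondecreasing, with $\chi(y)=y$ for $y\leqslant1/3$. With $\hat u=e^{-\widehat G}$, put
\[
U_-=\int_0^{\hat u}e^{\eps\ell}\chi\big((1+\delta)my^\delta e^{-\eps\ell}\big)\,\dd y.
\]
This is strictly increasing and convex in $\hat u$, and nondecreasing in $\ell$. So $\Lc U_->0$. Moreover $U_-\leqslant\min(e^{-G_1},\frac12e^{\eps\ell}\hat u)$. It follows that $U_-\leqslant e^{-H}$, with equality on $\{\omega\leqslant1/5\}$. Finally, $U_-$ is at least an absolute constant times $u^{1+\delta}$.

\underline{Step 3: the equation.} The function $a=e^H\Lc e^{-H}$ is positive on $\{\omega\leqslant1/5\}$. Choose a smooth positive function $\tilde a\geqslant a$ which equals $a$ on $\{\omega\leqslant1/6\}$. Choose a cutoff $\zeta$, compactly supported where these functions are defined. On $\Rc_1$, we require $\zeta=1$ where $\omega\geqslant1/10$, and $\zeta=0$ where $\omega\leqslant1/20$. Consider
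\begin{equation}\label{eq:Y}
\Dc Y+\zeta^2\Big(\frac\kappa2\partial_x^2Y-\kappa\,\partial_xH\,\partial_xY+aY-\tilde aY^{k+1}\Big)=0,\qquad Y=1\text{ for large }\ell.
\end{equation}
After division by $\Dc\ell$, this is a backward semilinear degenerate parabolic equation with time $\ell$. Its coefficients are smooth. Its characteristic diffusion preserves $\Rc_1$ and stays in a compact set over bounded time intervals. The constants $0$ and $1$ are a subsolution and a supersolution.

The nonlinear Feynman--Kac formula \cite{PP} therefore gives a solution with $0<Y\leqslant1$, and differentiation of the stochastic flow shows that it is smooth. On $[0,1]$, the $Y$-derivative of the nonlinearity is bounded above independently of $k$, and all its derivatives grow polynomially in $k$. Gronwall's lemma, applied to the successively differentiated equations, shows that each local $C^j$ norm of $Y$ grows at most polynomially in $k$.

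Choose $C\geqslant1$, independent of $k$, with $\tilde a\leqslant C\Lc U_-/U_-$. The function $C^{-1/k}U_-e^H$, extended by the constant $C^{-1/k}$ to $\{\omega\leqslant1/5\}$, is a subsolution on $\Rc_1$. By comparison,
\begin{equation}\label{eq:lower}
Y\geqslant C^{-1/k}U_-e^H\qquad\text{on }\Rc_1.
\end{equation}
On the open set $\mathcal O=\operatorname{int}\Rc_1\cap\{1/10<\omega<1/6\}$, we deduce
\[
\Lc_H(1-Y)=aY(1-Y^k)\geqslant C^{-1}ak(1-Y).
\]
The Feynman--Kac formula up to the exit time of a small ball gives $1-Y=O(k^{-N})$ for every $N$, locally uniformly in $\mathcal O$. By interpolation with the polynomial bounds, $Y\to1$ in $C^2$ on compact subsets of $\mathcal O$.

Put $F=H-\log Y$. Near $\mathcal K$ we have
\[
\Lc e^{-F}=e^{-R}e^{-F},\qquad R=k(F-H)-\log\tilde a.
\]
For large $k$, the form $Q_F$ is coercive and $\Sc F<h$ on $\mathcal K\cap\{\omega=1/8\}$.

\underline{Step 4: the maximum principle.} The relation $\Lc\Sc=(\Sc+2)\Lc$ gives $\Lc_F\Sc F=e^{-R}(\Sc R-2)$. If $\Sc F$ attains its maximum over $\mathcal K$ at a point where $\omega>1/8$, then $\Lc_F\Sc F\leqslant0$ there. Hence $\Sc F\leqslant\Sc H+O(1/k)$ at that point. In all cases, $\Sc F<h$ on $\mathcal K$ for large $k$.

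Suppose that $Q_F$ fails to be coercive somewhere in $\mathcal K$. Among such states, choose $X$ with $\ell$ maximal. Then $\omega(X)>1/8$. Since $\Rc_0$ is invariant and $\Dc\ell>0$, continuity shows that the hypotheses of Proposition \ref{pr:null} hold at $X$. We obtain $V\neq0$ with $Q_F(V)=0$ and
\[
0\leqslant B_R(V)+4\|v^0\|^2=-kQ_H(V)-B_{\log\tilde a}(V)+4\|v^0\|^2.
\]
Since $Q_H$ is uniformly coercive on $\mathcal K$, this is impossible for large $k$. Thus $Q_F\geqslant0$ on $\mathcal K$.

\underline{Step 5: convergence.} Write $U=e^{-F}=Ye^{-H}$. By \eqref{eq:lower}, for large $k$ the function $F$ is bounded above on $K_0$ independently of all the parameters.

Start $X_t$ from $X\in K_0$, and stop it when $Y\geqslant1-\eta$. For large $k$, this happens before it leaves $\mathcal K$, and hence within a time bounded independently of $k$. Until then, $e^{-R}\leqslant\tilde a(1-\eta)^k$. The Feynman--Kac formula and \eqref{eq:H} give, for large $k$ and all $X\in K_0$,
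\[
U(X)\geqslant e^{-O(\eta)}\,\E\Big[\min\Big(m\inf_tu(X_t)^{1+\delta},\ e^{-2\eps r_\infty}\Big)\Big].
\]
By Proposition \ref{pr:u}(2), the lower limit of the right-hand side is at least $\Pi(X)$ as $m\to\infty$ and $\eps,\eta\to0$.

Now start from $X_*$. Choose $L=L(m)$ such that, with probability at least $1-1/m$, the martingale $\Pi(X_t)$ leaves $(m^{-2},1-1/m)$ before $\ell$ reaches $L$. Stop at the first of these two times, or earlier if $\omega$ reaches $1/8$. By \eqref{eq:H}, up to a factor $e^{O(\eta)}$, we have $U\leqslant\min(m\Pi,e^{\eps\ell})$ on $\mathcal K$, and $U\leqslant e^{\eps\ell}\Pi$ where $\omega=1/8$. The stopped process $U(X_t)$ is a submartingale, so
\[
U(X_*)\leqslant e^{O(\eta)+\eps L}\big(\Pi(X_*)+2/m\big).
\]
It remains to let $m\to\infty$, with $\eps$, $\eps L$ and $\eta$ tending to zero and $k$ large enough at each stage.
\end{proof}

\subsection{Proofs of the main results}

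\begin{proof}[Proof of Theorem \ref{th:boundary}]
Assume first that $\kappa<8/3$ and that there are marked points on both sides. Let $X_\lambda$ be the state with points $g_\lambda(z_j(\lambda))$ and with $s=\sum_j\log|g_\lambda'(z_j(\lambda))|$, computed in a chart containing the points. Restrict $\lambda$ to a small closed disk. After a fixed dilation and a fixed shift of $s$, these states form a set $K_0$ as in Proposition \ref{pr:approx}.

Fix $\lambda_0$. Precompose $f_\lambda$ with $\psi_{\lambda_0}^{-1}$ near $\R\cup\{\infty\}$, and postcompose it with a holomorphic family of conformal maps defined near $\overline{\Omega_{\lambda_0}}$. We can arrange that the new family is $\mathrm{id}+(\lambda-\lambda_0)v+O((\lambda-\lambda_0)^2)$, where $v$ is holomorphic and bounded near $\overline{\Hh^*}$ and $v(0)=0$. The expansion in Lemma \ref{lm:B} then gives
\[
\partial_\lambda\partial_{\bar\lambda}\big(F(X_\lambda)-h\log\psi_\lambda'(0)\big)\big|_{\lambda_0}=B_F(V)+2h\|v^0\|^2
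\]
for some $V=(v,\xi,\sigma)$ independent of $F$. By \cite[Corollary II.4.2]{TT} and \cite{W19}, $\IL$ is a potential for the Weil--Petersson metric. In our normalization, this means $\partial_\lambda\partial_{\bar\lambda}\IL(\partial\Omega_\lambda)|_{\lambda_0}=2\|v'\|^2$. Therefore
\[
F_i(X_\lambda)-h\log\psi_\lambda'(0)-\frac c{24}\IL(\partial\Omega_\lambda)
\]
is subharmonic. Take for $X_*$ the state at the center of the disk. Fatou's lemma passes the mean value inequality to the limit, which is a continuous function.

If one side has no marked point, add the points $f_\lambda(\pm1+\ii y)$. Use the class of those chords in $\tau_\lambda$ which avoid the short arcs joining the new points to the boundary. As $y\to0$, the probabilities converge locally uniformly, because $\gamma$ does not hit $\pm1$.

For $\kappa=8/3$, it suffices to show that $\Pi_\kappa\to\Pi_{8/3}$ as $\kappa\uparrow8/3$, since \eqref{eq:restr} gives a locally uniform lower bound. Let $\phi(X)=\sup\Phi_D'(0)$, over the corridors of class $\tau$. This function is lower semicontinuous, and $\Pi_\kappa(X)\geqslant\E_\kappa[\phi(X_t)^h]$. Driving all the curves by the same Brownian motion, we get
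\[
\liminf_{\kappa\uparrow8/3}\Pi_\kappa(X)\geqslant\E_{8/3}[\phi(X_t)^{5/8}].
\]
At $\kappa=8/3$, the quantity $\phi(X_t)^{5/8}$ dominates $\Pp(\gamma\subset D\mid\gamma[0,t])$ for each such corridor. Letting $t\to\infty$ gives $\liminf\Pi_\kappa(X)\geqslant\Pi_{8/3}(X)$. The probabilities of all the classes sum to one, so convergence follows.
\end{proof}

Taking $f_\lambda=\mathrm{id}$ in Theorem \ref{th:boundary} proves the first part of Theorem \ref{th:main} for finite obstacles. The next lemma gives the general case.

\begin{lemma}\label{lm:finite}
Let $\kappa\leqslant4$. If the subharmonicity in Theorem \ref{th:main} holds for all finite obstacles, then it holds for all obstacles.
\end{lemma}

\begin{proof}
Fix $\gamma_0\in\tau$ and a countable dense set $S\subset\Hh$. Let $E^\eta$ be the open $\eta$-neighborhood of $E$ in $\Hh$, with $\eta$ small. Let $A_\eta$ be the set of chords which miss $S$ and are homotopic to $\gamma_0$ in the complement of every finite subset of $S\cap E^\eta$.

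A chord in $A_\eta$ misses $E^\eta$, since otherwise it separates two points of $S\cap E^\eta$ which $\gamma_0$ does not separate. It also belongs to $\tau$. To see this, enclose it and $\gamma_0$ in a finitely connected polygonal domain missing $E^{\eta/2}$. Fill in the holes that miss $E$, and choose a point of $S\cap E^\eta$ in each remaining hole. These points detect homotopy in the resulting domain. Conversely, every chord in $\tau$ which misses $S$ belongs to $A_\eta$ for small $\eta$.

Thus $-\log\Pp(\gamma\in f_\lambda(A_\eta))$ is an increasing limit of subharmonic functions, and it decreases to $-\log\Pp(\gamma\in\tau_\lambda)$ as $\eta\to0$. These functions are locally bounded, because SLE stays in any corridor with positive probability. The mean value inequality passes to both limits. The final function is upper semicontinuous by Fatou's lemma, since $\{\lambda:\gamma\in\tau_\lambda\}$ is open.
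\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BM}]
For $0<\Re\lambda_i<1$, move $S_i$ in its conformal coordinate by
\[
w\longmapsto w+(2\lambda_i-1)\min(\Re w,1-\Re w),
\]
and fix all other points. This is a holomorphic motion based at $\lambda_i=1/2$. The moving obstacle is $E_{\Re\lambda}$, and a change of $\Im\lambda$ is an isotopy preserving it. By Theorem \ref{th:main}, $-\log\Pp(\gamma\in\tau_{\Re\lambda})$ is plurisubharmonic in $\lambda$. It is therefore convex in $\Re\lambda$. For the last statement, take the $S_j$ to be round annuli centered at the $z_j$.
\end{proof}

\section{Failure for $\kappa>8/3$}\label{sec:fail}

We now prove the second part of Theorem \ref{th:main}. Let $8/3<\kappa\leqslant4$, so that $c>0$. By Lemma \ref{lm:finite}, it suffices to find one obstacle, finite or not, for which subharmonicity fails. We show that rapid oscillations of the boundary of a disk make it easier to avoid.

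For a closed Jordan region $E\subset\Hh$, let $P(E)$ be the probability that $\gamma$ misses $E$ and leaves it on its left. By monotonicity, we can choose $\rho<1/10$ at which $\rho\mapsto P(\overline B(\ii,\rho))$ is differentiable. Let $E=\overline B(\ii,\rho)$. For a large integer $N$, set
\[
v(w)=\frac\rho{4N}\Big(\frac\rho{w-\ii}\Big)^N,\qquad f_\lambda=\mathrm{id}+\lambda v,\qquad\eps=(2\rho)^N.
\]
Constants below are independent of $N$. The function $v$ is $1/4$-Lipschitz outside $E$. So $f_\lambda$, for $|\lambda|<2$, is a holomorphic motion of $\partial E$, and $f_\lambda(\partial E)$ bounds a region $E_\lambda\subset\Hh$. Subharmonicity would give
\begin{equation}\label{eq:contra}
\log P(E)\geqslant\fint_{|\lambda|=1}\log P(E_\lambda).
\end{equation}

We have $|v|\leqslant\eps$ outside $B(\ii,1/2)$. With the notation of the introduction, it follows that $g_\lambda-\mathrm{id}$, $\log\psi_\lambda'(0)$ and $\IL(\partial\Omega_\lambda)$ are $O(\eps)$. Let $E'=\overline B(\ii,\rho+C\eps)$, and let $E_\lambda'$ be the region bounded by $f_\lambda(\partial E')$. For large $C$, we have $E_\lambda\subset g_\lambda(E_\lambda')$.

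Write $\mathcal B(A,A';\Omega)$ for the Brownian loop measure of the loops in $\Omega$ which meet both $A$ and $A'$. The conformal covariance of SLE in multiply connected domains \cite{La}, applied to $\psi_\lambda$ on $\Hh\setminus E'$, states that
\begin{equation}\label{eq:cov}
P(g_\lambda(E_\lambda'))=\psi_\lambda'(0)^{-h}P(E')\,\E'\big[e^{c\Delta_\lambda(\gamma)/2}\big].
\end{equation}
Here $\E'$ is the expectation conditioned on the event defining $P(E')$, and
\[
\Delta_\lambda(A)=\mathcal B(A,E';\Hh)-\mathcal B(f_\lambda(A),E_\lambda';\Omega_\lambda).
\]

Let $\Gamma\subset\Hh$ be a smooth Jordan curve surrounding $E'$. The restriction formula for the Loewner energy (\cite[Theorem 4.1]{W21} and \cite[Theorem 1.2]{CW}), applied to $\Gamma$ and to $\R\cup\{\infty\}$, gives
\[
12\Delta_\lambda(\Gamma)=\IL(f_\lambda(\Gamma))-\IL(\Gamma)-\IL(\partial\Omega_\lambda).
\]
Let $\mathcal G_\lambda$ be the classical Grunsky operator of $f_\lambda\circ\varphi$, where $\varphi$ is a conformal map onto the exterior $\Gamma^{\mathrm e}$ of $\Gamma$. It depends holomorphically on $\lambda$. By \cite{TT,W19},
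\[
\IL(f_\lambda(\Gamma))=-12\log\det(I-\mathcal G_\lambda^*\mathcal G_\lambda)=12\sum_{j\geqslant1}\frac1j\operatorname{tr}(\mathcal G_\lambda^*\mathcal G_\lambda)^j.
\]
Each term is a power of a Schatten norm, and is therefore subharmonic. Applying Parseval's identity to the term $j=1$, we obtain
\[
\fint\Delta_\lambda(\Gamma)\geqslant\frac1{\pi^2}\int_{\Gamma^{\mathrm e}\times\Gamma^{\mathrm e}}\Big|\partial_w\partial_{w'}\frac{v(w)-v(w')}{w-w'}\Big|^2-O(\eps).
\]
The kernel equals $v'''/6$ on the diagonal. If $\Gamma^{\mathrm e}$ contains $B(\ii+2\rho,\rho/2)$, the mean value inequality bounds the integral below by a positive constant times $4^{-N}$.

Let $\Gamma$ exhaust the component of $\Hh\setminus\gamma$ containing $E'$. By dominated convergence, $\Delta_\lambda(\Gamma)\to\Delta_\lambda(\gamma)$, and the circle means converge as well. Under the conditioned law, the disk $B(\ii+2\rho,\rho/2)$ lies on the right of $\gamma$ with probability bounded below. Jensen's inequality in \eqref{eq:cov} now gives, for some $c_1>0$,
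\[
\fint\log P(E_\lambda)\geqslant\log P(E')+c_14^{-N}-O(\eps)=\log P(E)+c_14^{-N}-O(\eps).
\]
The last equality uses the choice of $\rho$. Since $\eps<5^{-N}$, this contradicts \eqref{eq:contra} for large $N$. The proof of Theorem \ref{th:main} is complete.\qed

\end{document}
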